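\documentclass[11pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{{\mathcal O}}
\newcommand{\Rr}{{\mathcal R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Fluid structure interaction with rough boundaries:\\ uniqueness through collisions and settling in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rigid bodies in a Navier-Stokes fluid with no-slip conditions, with no regularity assumption on the boundaries. First, we show that in dimension two weak solutions are unique up to collision, for bodies of arbitrary shape in any bounded container. They are unique for all time if colliding bodies stick together. Then, in dimension three, we consider Gaussian self-affine surfaces of index $s$ and arbitrarily small amplitude. For $s<4/3$, almost surely, heavy bodies of given arbitrary shapes cannot settle over such a floor without hitting it in finite time, whatever the initial data. The same holds for rough grains over a flat floor. For all $s<2$, a sufficiently massive body thrown at the floor hits it with nonzero speed. No symmetry is assumed.
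\end{abstract}

\section{Introduction}
A model of sedimentation should tell whether a solid sinking in a viscous liquid reaches the bottom, and how the motion goes on if it does. For $N$ homogeneous rigid bodies in an open container $\Omega\subset\R^d$, $d=2,3$, the usual model is the following.
\begin{description}
\item[i)] The solids have densities $\overline\rho^i>0$. They occupy compact connected sets of positive measure $S^i(t)=\Rr^i_tS^i_0$, where the $\Rr^i_t$ are affine isometries. The sets $S^i_0\subset\Omega$ are pairwise disjoint.
\item[ii)] In the rest of $\Omega$, the velocity and the pressure obey
$$\overline\rho\,(\pa_tv+v\cdot\na v)-\mu\Delta v+\na p=\overline\rho f,\qquad \dv v=0 .$$
\item[iii)] The fluid is at rest on $\pa\Omega$, and has the velocity of the $i$-th solid on $\pa S^i(t)$.
\item[iv)] Each solid follows Newton's laws, driven by the fluid stress and by the force $\overline\rho^if$.
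\end{description}

With smooth boundaries, the answer is at odds with experience. A disk or a ball falling under gravity never touches a flat wall \cite{Hes,Hi,HT}. Surface roughness is a classical explanation \cite{SL}, and G\'erard-Varet and Hillairet \cite{GH} gave it a mathematical basis. They built unique strong solutions up to collision for planar $C^{1,\alpha}$ boundaries. They also showed that a body with tip $x_2=|x_1|^{1+\alpha}$, falling vertically, hits the wall exactly when $\alpha<1/2$.

This example and its three-dimensional successors (see \cite{GH2,JNOR} and the survey \cite{Os}) involve one singular point, which symmetry keeps aimed at the wall. After a slight rotation, the closest point is a smooth one. Measured surfaces are different: they are rough everywhere, and close to self-affine over a wide range of scales \cite{Pe}.

{\em Our purpose is to treat such surfaces, with no symmetry and no constraint on the motion.} Roughly, we prove two things.
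\begin{enumerate}
\item {\em In the plane, the Cauchy problem needs no boundary regularity at all. With a sticking law, it has a unique global solution.}
\item {\em In space, an arbitrarily small self-affine roughness forces collision for all initial data.}
\end{enumerate}

\medskip
We first recall the weak formulation \cite{DE,Fe}, which gives a meaning to i)--iv) for irregular sets. The field $v$ is extended by the rigid velocities in the solids and by zero outside $\Omega$. We set
$$\rho(t)=\overline\rho+\sum_i(\overline\rho^i-\overline\rho)\mathbf 1_{S^i(t)} .$$
For a configuration $S=(S^i)$, with $D$ the symmetric gradient, let
$$\mathcal V(S)=\{\varphi\in C_c^\infty(\Omega),\ \dv\varphi=0,\ D(\varphi)=0\mbox{ near }\cup_iS^i\}.$$
Its closures in $L^2$ and $H^1$ are denoted $H(S)$ and $V(S)$. A {\em test field} is a smooth divergence-free $\varphi(t,x)$ such that $D(\varphi)=0$ near $\{(t,x),\ x\in\cup_iS^i(t)\}$, supported in a compact subset of $\Omega$ on compact time intervals. By mollification in time, fields that are only Lipschitz in $t$ may also be used.

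We always assume one of the following: $\Omega$ is bounded and $f\in L^2_{loc}([0,\infty);W^{1,\infty})$, or $f=-ge_d$ with $g>0$. In the second case $\int\rho f\cdot\varphi$ is read as $\int(\rho-\overline\rho)f\cdot\varphi$, which is the same for test fields.

\begin{definition}\label{defweak}
A {\em weak solution} on $[0,T)$ with initial velocity $v_0\in L^2(\Omega)$ consists of locally Lipschitz paths $\Rr^i_t$ starting at the identity, and of $v\in L^\infty_{loc}([0,T);L^2)\cap L^2_{loc}([0,T);H^1)$, such that:
\begin{description}
\item[i)] the sets $S^i(t)$ and $\R^d\setminus\Omega$ are disjoint up to null sets;
\item[ii)] for a.e. $t$, $v(t)\in V(S(t))$ and $v(t,\Rr^i_ty)=\pa_t\Rr^i_ty$ a.e. on $S^i_0$;
\item[iii)] for each test field $\varphi$ and a.e. $t$,
\begin{equation}\label{var}
\int\rho v\cdot\varphi(t)-\int\rho_0v_0\cdot\varphi(0)=\int_0^t\!\!\int\Bigl(\rho v\cdot(\pa_t\varphi+v\cdot\na\varphi)-\mu\na v:\na\varphi+\rho f\cdot\varphi\Bigr).
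\end{equation}
\end{description}
It is a {\em Leray solution} if moreover, for a.e. $t$,
\begin{equation}\label{energy}
\frac12\int\rho|v|^2(t)+\mu\int_0^t\!\!\int|\na v|^2\le\frac12\int\rho_0|v_0|^2+\int_0^t\!\!\int\rho f\cdot v .
\end{equation}
\end{definition}

Global weak solutions were constructed by San Mart\'{\i}n, Starovoitov and Tucsnak \cite{SST} and by Feireisl \cite{Fe}. Two gaps in this theory are pointed out in \cite{GH}. First, existence requires no smoothness, but uniqueness was unknown, even in the plane and before collision. Glass and Sueur \cite{GS} have since proved it for a smooth body in a smooth container. Their proof uses Stokes regularity up to the boundary. Second, uniqueness can fail after contact \cite{St}, so that a contact law must be added. We use the simplest one, which appears in the existence results of \cite{Fe,BN}.

\begin{definition}
A weak solution is {\em sticking} if the following holds. When $S^i(t_0)$ meets $S^j(t_0)$, $(\Rr^j_t)^{-1}\Rr^i_t$ is constant for $t\ge t_0$. When $S^i(t_0)$ meets $\pa\Omega$, $\Rr^i_t$ is constant for $t\ge t_0$.
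\end{definition}

\begin{theorem}{\bf (Existence and uniqueness through collisions)}\label{theo1}

\smallskip
For any open set $\Omega$, any solids and any $v_0\in L^2(\Omega)$, there is a sticking Leray solution on $[0,\infty)$. If $d=2$ and $\Omega$ is bounded, then:
\begin{description}
\item[i)] every weak solution coincides with it up to the first collision;
\item[ii)] every sticking weak solution coincides with it for all time.
\end{description}
\end{theorem}
The new part is uniqueness. Existence is in substance due to Feireisl, and we include a short proof suited to our generality. The boundaries may be fractal, or even have positive area. This freedom is useful even for smooth bodies, whose unions have cusps. By Proposition \ref{density} below, point i) applies to the weak solutions of \cite{GH}, for all the solids allowed there, in any finitely connected container without punctures. In place of the $H^2$ and BMO bounds of \cite{Ta,GH}, the proof uses half a derivative in time.

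\medskip
The second part of the paper concerns the occurrence of collisions. There, $d=3$, $f=-ge_3$, and $\overline\rho^i>\overline\rho$ for all $i$. Let $\Sigma$ be the torus $\R^2/{\mathbb Z}^2$ or the unit sphere. Let $(\phi_j)$ be an orthonormal basis of real eigenfunctions of $-\Delta_\Sigma$, with eigenvalues $\lambda_j$. A {\em rough field of index $s\in(0,2)$} is
\begin{equation}\label{field}
X=X_0+\eps\sum_j(1+\lambda_j)^{-\frac{s+1}2}\,\xi_j\,\phi_j ,
\end{equation}
where $X_0$ is any deterministic Lipschitz function, $\eps>0$ is arbitrary, and the $\xi_j$ are independent standard Gaussian variables. Almost surely, $X-X_0\in C^{s'}(\Sigma)$ for all $s'<s$, see \cite{Kah,LS}. For $s<1$, this is the standard self-affine surface with Hurst exponent $s$. Measured values are often close to $0.8$ \cite{Pe}. For $s>1$, the random part is $C^{1,\alpha}$ for all $\alpha<s-1$.

A {\em rough grain} is a solid isometric to $\{ry,\ |y|=1,\ 0\le r\le e^{X(y)}\}$, with $X$ a rough field on the sphere. We consider three situations.
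\begin{description}
\item[(A)] $\Omega=\{x_3>X(x_1,x_2)\}$, with $X$ a periodic rough field. The solids have arbitrary deterministic shapes.
\item[(B)] $\Omega=\{x_3>0\}$, and the solids are rough grains.
\item[(C)] $\Omega$ is any bounded open set, and the solids are independent rough grains with $s>2/3$.
\end{description}
Let $z^i$ be the height of the $i$-th center of mass, $W^i=(\overline\rho^i-\overline\rho)g|S^i_0|$ the apparent weight, and
$$E_0=\frac12\int\rho_0|v_0|^2+\sum_iW^i\bigl(z^i(0)-\inf_\Omega x_3\bigr).$$
Our main result is the following.

\begin{theorem}{\bf (Roughness forces collision)}\label{theo2}

\smallskip
Let $s<4/3$. In each of the situations (A), (B), (C), there is almost surely a constant $C$ with the following property. For all initial positions and velocities, and every Leray solution on $[0,\infty)$, some solid touches $\pa\Omega$ before the time $C(1+E_0)$.

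In situation (C), if the solution is sticking, then after that time all the grains are at rest and attached to the wall, directly or through other grains.
\end{theorem}
In particular, take a ball in situation (A), with $X_0=0$. It never reaches the floor if $\eps=0$, by \cite{HT}. For every $\eps>0$, almost surely, it always does. With enough inertia, collisions occur in the whole range below $C^{1,1}$.

\begin{theorem}{\bf (Impact with nonzero speed)}\label{theo3}

\smallskip
Let $s<2$, and consider one solid of mass $m$ in situation (A) or (B). Almost surely, for each $L\ge1$ there is $\kappa>0$, independent of $m$, with the following property. Assume that the center of mass starts at height $z(0)\le L$ with vertical velocity $-U$, where $L^{-1}\le U\le L$. Assume also that
$$\Lambda_0:=\frac12\int\rho_0|v_0|^2-\frac12mU^2\quad\mbox{satisfies}\quad1+\Lambda_0\le\kappa m .$$
Then every Leray solution on $[0,\infty)$ has a finite first collision time $T_*$, and $\dot z\le-U/2$ a.e. on $(0,T_*)$.
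\end{theorem}
The two exponents are natural. For one axisymmetric tip $|x|^s$ with $s>4/3$, the drag at distance $h$ is of order $h^{4/s-3}$ \cite{GH2}. It is thus unbounded for $s>4/3$, and ceases to be integrable at $s=2$. We do not know whether all solutions collide when $4/3\le s<2$.

As in \cite{GH,JNOR}, collision follows from \eqref{var} with a test field equal to $e_3$ on the solids. The difficulty is that we do not know where the contact takes place, and the dynamics may select exceptional positions. We show that almost surely, {\em for all positions at once}, the gap is thin only in a bounded number of small spots. We then build a vector potential that is small on all these spots simultaneously. This step is three-dimensional: in the plane, fluid is trapped between two spots.

\medskip
Section 2 contains two tools that do not depend on boundary regularity. Theorem \ref{theo1} is proved in Section 3, and Theorems \ref{theo2} and \ref{theo3} in Section 4. The probabilistic estimates are in the appendix.

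\section{Regularity properties in arbitrary domains}
Let $V\subset H\subset V'$ be a Gelfand triple of separable Hilbert spaces, and $|\cdot|$ the norm of $H$. For an interval $I$, set
$$[u]_I^2=\int_I\int_I\frac{|u(t)-u(t')|^2}{|t-t'|^2}\,dt\,dt' .$$
Functions on $(0,\tau)$ are extended by zero to negative times, and we write
$$[u]_\tau=[u]_{(-\infty,\tau)},\qquad\|u\|_\tau=\|u\|_{L^2(0,\tau;V)}+[u]_\tau .$$
Recall that $[u]_\R^2$ is a multiple of $\int|\xi||\hat u|^2d\xi$. Even reflection across $t=\tau$ gives a function on $\R$ with seminorm at most $2[u]_\tau$.

If $K(t)$ are bounded operators on $H$ with $K(0)=0$, then
\begin{align}
[Ku]_\tau&\le C\tau^{1/2}\|K'\|_{L^2(0,\tau)}\bigl([u]_{(0,\tau)}+\|u\|_{L^\infty(0,\tau;H)}\bigr),\label{prod1}\\
[Ku]_\tau&\le C\|K'\|_{L^\infty(0,\tau)}\bigl(\tau[u]_\tau+\tau^{1/2}\|u\|_{L^2(0,\tau;H)}\bigr).\label{prod2}
\end{align}
To see this, split the increment as $K(t)(u(t)-u(t'))+(K(t)-K(t'))u(t')$ for $t'<t$. In \eqref{prod1}, the region $t'<0$ contributes $\int_0^\tau|Ku|^2dt/t$, and $\|K(t)\|^2\le t\|K'\|_{L^2}^2$.

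The use of half derivatives for parabolic problems is classical, see \cite{Kap}. We need the following form.

\begin{proposition}\label{half}
\begin{description}
\item[i)] Let $A:V\to V'$ be bounded, symmetric and coercive. Let $u\in L^2(0,\tau;V)$, $G\in L^2(0,\tau;H)$ and $F\in L^2(0,\tau;V')$ satisfy
$$(u-G)'+Au=F,\qquad(u-G)(0)=0 .$$
Then $\|u\|_\tau\le C\bigl(\|F\|_{L^2(0,\tau;V')}+[G]_\tau\bigr)$.
\item[ii)] Let $M(t)\ge c>0$ be a Lipschitz family of bounded symmetric operators on $H$. If $u\in L^2(0,2\tau;V)$ and $(Mu)'\in L^2(0,2\tau;V')$, then $[u]_{(0,\tau)}<\infty$.
\item[iii)] If $V$ and $H$ are subspaces of $H^1(\R^2)$ and $L^2(\R^2)$, with equivalent norms, then $\|u\|_{L^4((0,\tau)\times\R^2)}\le C\|u\|_\tau$.
\end{description}
The constants do not depend on $\tau$.
\end{proposition}

{\bf Proof of the proposition.} i) Assume $[G]_\tau<\infty$. Extend $F$ by zero, and $G$ by reflection across $\tau$. Define $u_1$ on $\R$ by $(i\xi+A)\hat u_1=\hat F+i\xi\hat G$. We pair this equation with $\hat u_1$, and take real and imaginary parts:
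$$|\xi||\hat u_1|^2+\|\hat u_1\|_V^2\le C\bigl(\|\hat F\|_{V'}\|\hat u_1\|_V+|\xi||\hat G||\hat u_1|\bigr).$$
Hence $u_1$ obeys the stated bound on $\R$. On $(-\infty,\tau)$, the difference $y=u-u_1$ belongs to $L^2(V)$ and solves $y'+Ay=0$. So $|y|^2$ is nonincreasing and integrable at $-\infty$, which forces $y=0$.

ii) Reflect $u$ and $M$ evenly across $0$, and multiply $u$ by a cut-off equal to $1$ on $(-\tau,\tau)$. Then $u\in L^2(\R;V)$ and $P=Mu\in H^1(\R;V')$. With $\Delta_hu=u(\cdot+h)-u$, we have
$$(\Delta_hP,\Delta_hu)_H\ge\frac c2|\Delta_hu|^2-Ch^2|u|^2 .$$
On the other hand, by Plancherel's formula,
$$\int_\R\Bigl|\int_\R(\Delta_hP,\Delta_hu)_H\,dt\Bigr|\frac{dh}{h^2}\le C\int_\R|\xi|\,\|\hat P\|_{V'}\|\hat u\|_V\,d\xi<\infty .$$
Integration of the first inequality against $h^{-2}dt\,dh$ over $|h|<\tau$ gives the claim.

iii) Reflect $u$ across $\tau$. The Sobolev imbeddings $\dot H^{1/2}(\R^2)\subset L^4$ and $\dot H^{1/4}(\R)\subset L^4$, the second with values in a Hilbert space, give
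$$\|u\|_{L^4}^2\le C\iint|\xi|^{1/2}|k|\,|\hat u(\xi,k)|^2\,d\xi\,dk .$$
We conclude with $2|\xi|^{1/2}|k|\le|\xi|+|k|^2$. \hfill$\square$

\medskip
The next statement is only used to compare Definition \ref{defweak} with the one in \cite{GH}. It is an elementary case of spectral synthesis \cite{Hed}.

\begin{proposition}\label{density}
Let $\Omega\subset\R^2$ be bounded, and assume that $\R^2\setminus\Omega$ has finitely many components, none of them a point. Let $S^i\subset\Omega$ be pairwise disjoint closures of connected open sets $O^i$. Then every divergence-free $v\in H^1_0(\Omega)$ with $D(v)=0$ in $\cup_iO^i$ belongs to $V(S)$.
\end{proposition}

{\bf Proof of the proposition.} Write $v=\na^\bot\psi$ on $\R^2$. Let $K$ be one of the $S^i$, or a component of $\R^2\setminus\Omega$ (intersected with a large closed disk, if unbounded). Let $\phi$ be $\psi$ minus a stream function of the corresponding rigid field, which is zero for the wall.

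Every small circle centered on $K$ meets $O^i$, where $\na\phi=0$, or meets the wall, where the $C_c^\infty$ approximations of $v$ vanish. We apply Poincar\'e's inequality on these circles, and then Sobolev's inequality. For disks $B$ of small radius $r$ centered on $K$, this gives
\begin{equation}\label{circles}
\|\na\phi\|_{L^2(B)}+\osc_B\phi\le Cr\|\na^2\phi\|_{L^2(B)} .
\end{equation}
Letting $r\to0$, we find $\na\phi=0$, hence $\na^2\phi=0$, a.e. on $K$. So the $L^2$ norm $\eps(r)$ of $\na^2\phi$ on the $r$-neighborhood of $K$ tends to zero.

Cover the $r/2$-neighborhood of $K$ by $O(r^{-2})$ such disks, with bounded overlap. As $K$ is connected, \eqref{circles} and the Cauchy-Schwarz inequality give $\osc_K\phi\le C\eps(r)$. We can thus normalize $\phi=0$ on $K$. Let $\chi_r$ be a cut-off at scale $r$, equal to $1$ near $K$ and supported in its $r/2$-neighborhood. By \eqref{circles}, $\|\chi_r\phi\|_{H^2}\le C\eps(r)$. It remains to subtract $\chi_r\phi$ from $\psi$ for each $K$, and to mollify. \hfill$\square$

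\section{Weak solutions}
This section contains the proof of Theorem \ref{theo1}. We prove existence and uniqueness up to the first collision, and then argue by induction on $N$. For this induction we allow inhomogeneous solids, whose densities are bounded above and below and are carried by the motion.

\medskip
{\em Fixed coordinates.} We use a change of variables in the spirit of \cite{IW,Ta}. Let $\mathcal Q$ be the finite-dimensional space of $N$-tuples $q=(q^i)$ of rigid vector fields. Take cut-offs $\chi^i\in C_c^\infty(\Omega)$ with disjoint supports, equal to $1$ near $S^i_0$. Let $P^i_q$ be a polynomial potential of $q^i$, linear in $q$, and let $\Phi_q$ be the time-one flow of $\sum_i\curl(\chi^iP^i_q)$.

The map $\Phi_q$ is a volume-preserving diffeomorphism of $\Omega$, smooth in $q$, and equal to the identity outside a compact set. For $|q|\le q_*$ small, it coincides near $S^i_0$ with the isometry $\exp q^i$. Hence
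$$T_q\psi=(\na\Phi_q\,\psi)\circ\Phi_q^{-1}$$
maps $\mathcal V(S_0)$ onto $\mathcal V(\Phi_qS_0)$, and likewise for the closures. We set $V=V(S_0)$ and $H=H(S_0)$, with the scalar product $\int\rho_0u\cdot\psi$.

For short times, any weak solution can be written $\Rr^i_t=\exp q^i(t)$, $v=T_qu$. The restriction of $u$ to $S^i_0$ is the velocity of the solid in its own frame. As $\exp$ is a local diffeomorphism, point ii) of Definition \ref{defweak} becomes $u(t)\in V$ and
\begin{equation}\label{kin}
\dot q=\mathcal K_qu,\qquad q(0)=0,
\end{equation}
where $\mathcal K_q:H\to\mathcal Q$ is linear, bounded and smooth in $q$. With $\rho_q=\rho_0\circ\Phi_q^{-1}$, define
\begin{gather*}
(M_qu,\psi)_H=\int\rho_qT_qu\cdot T_q\psi,\qquad\langle A_qu,\psi\rangle=\mu\int\na T_qu:\na T_q\psi,\qquad\langle l_q,\psi\rangle=\int\rho_qf\cdot T_q\psi,\\
\langle B_q(u,u'),\psi\rangle=\int\rho_qT_qu\cdot\bigl(\pa_qT_q[\mathcal K_qu']\psi+T_qu'\cdot\na T_q\psi\bigr).
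\end{gather*}
We substitute $x=\Phi_q(y)$ in these integrals, so that $\rho_q$ becomes $\rho_0$. We see that $M_0=I$, and that
$$M_q:H\to H,\qquad A_q:V\to V',\qquad B_q:(H\cap L^4)^2\to V'$$
are bounded and depend smoothly on $q$. Moreover $M_q\ge c>0$. The form $l_q$ is bounded on $H$ and Lipschitz in $q$, with constants that are square integrable in time. Equation \eqref{var} is equivalent to
\begin{equation}\label{fixed}
(M_qu)'+A_qu=B_q(u,u)+l_q\ \mbox{ in }V',\qquad\langle M_qu,\psi\rangle\vert_{t=0}=\int\rho_0v_0\cdot\psi .
\end{equation}
Indeed, one gets \eqref{fixed} by taking $\varphi=T_{q(t)}\psi$ with $\psi\in\mathcal V(S_0)$, and by density. Conversely, one tests \eqref{fixed} with $T_{q(t)}^{-1}\varphi(t)$, which is Lipschitz with values in $V$.

\begin{proposition}{\bf (Existence up to collision)}\label{exist}

\smallskip
There is a Leray solution on an interval $[0,T_*)$, free of contact, weakly continuous in $L^2$, and satisfying \eqref{energy} for every $t$. If $T_*<\infty$, the positions converge as $t\to T_*$ to a configuration with a contact.
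\end{proposition}

{\bf Proof of the proposition.} We apply the Galerkin method to \eqref{kin}-\eqref{fixed}, with increasing finite-dimensional spaces $V_n\subset\mathcal V(S_0)$ whose union is dense in $V$. By \eqref{kin}, $\pa_t\rho_q+\dv(\rho_qT_qu)=0$. For $u\in\mathcal V(S_0)$, this gives
$$\langle B_q(u,u),u\rangle=\tfrac12\bigl(\pa_qM_q[\mathcal K_qu]u,u\bigr)_H .$$
So the approximations $(q_n,u_n)$ satisfy \eqref{energy}. In particular $\dot q_n$ is bounded, and $|q_n|\le q_*$ on a fixed interval $[0,\tau]$, where $u_n$ is bounded in $L^\infty(H)\cap L^2(V)$.

For fixed $\psi\in V_k$, the functions $(M_{q_n}u_n,\psi)_H$ are equicontinuous. Along a subsequence, $q_n\to q$ uniformly and $u_n(t)\rightharpoonup u(t)$ in $H$ for every $t$, with $u$ weakly continuous. Together with the $L^2(V)$ bound and Rellich's theorem, this yields strong convergence in $L^2(0,\tau;L^2_{loc}(\R^d))$. We can pass to the limit in \eqref{kin}, \eqref{fixed} and \eqref{energy}, and restart at time $\tau$.

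The cut-offs and potentials can be fixed in the frames of the solids. So, on bounded time intervals, $\tau$ is bounded below as long as the distances between the solids, and from the solids to $\pa\Omega$, are bounded below. Finally, by \eqref{energy}, the positions are Lipschitz up to $T_*$ if $T_*<\infty$. \hfill$\square$

\begin{proposition}{\bf (Uniqueness up to collision)}\label{uniq}

\smallskip
Let $d=2$ and $\Omega$ be bounded. Before $T_*$, every weak solution with the same data coincides with the solution of Proposition \ref{exist}.
\end{proposition}

{\bf Proof of the proposition.} If the two solutions agree on $(0,t_0)$ with $t_0<T_*$, then by \eqref{var} they solve the same Cauchy problem from $t_0$. So it is enough to show that two solutions $(q_1,u_1)$, $(q_2,u_2)$ of \eqref{kin}-\eqref{fixed} agree on some interval $(0,\tau)$. Constants may depend on the solutions, but not on the small number $\tau$.

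\medskip
{\em Step 1: Half a derivative.} By Ladyzhenskaya's inequality, $u_j\in L^4_{t,x}$. Hence $(M_{q_j}u_j)'\in L^2(V')$. As $q_j$ is Lipschitz, Proposition \ref{half} ii) gives $[u_j]_{(0,\tau)}\le C$.

\medskip
{\em Step 2: The difference.} The field $u=u_1-u_2$ satisfies $(u-G)'+A_0u=F$ and $(u-G)(0)=0$, where
\begin{align*}
G&=(I-M_{q_1})u+(M_{q_2}-M_{q_1})u_2,\\
F&=(A_0-A_{q_1})u+(A_{q_2}-A_{q_1})u_2+B_{q_1}(u_1,u_1)-B_{q_2}(u_2,u_2)+l_{q_1}-l_{q_2}.
\end{align*}
The operator $A_0$ is coercive by Poincar\'e's inequality. By Step 1 and \eqref{prod1}, $[G]_\tau$ is finite. Proposition \ref{half} i) then yields
\begin{equation}\label{diff}
\|u\|_\tau\le C\bigl(\|F\|_{L^2(0,\tau;V')}+[G]_\tau\bigr)<\infty .
\end{equation}

{\em Step 3: Absorption.} Let $q=q_1-q_2$. By \eqref{kin}, $|\dot q|\le C(|q|+\|u\|_H)$, so that
$$\|\dot q\|_{L^2(0,\tau)}\le C\|u\|_\tau,\qquad\sup_{(0,\tau)}|q|\le C\tau^{1/2}\|u\|_\tau .$$
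Thus the time derivative of $M_{q_2}-M_{q_1}$ is bounded by $C\|u\|_\tau$ in $L^2(0,\tau)$. We apply \eqref{prod2} to the first term of $G$ and \eqref{prod1} to the second:
$$[G]_\tau\le C\tau^{1/2}\|u\|_\tau .$$
Since $|q_1|\le C\tau$, we also have, with $L^4$ norms over $(0,\tau)\times\Omega$,
$$\|F\|_{L^2(0,\tau;V')}\le C\tau^{1/2}\|u\|_\tau+C\bigl(\|u_1\|_{L^4}+\|u_2\|_{L^4}\bigr)\|u\|_{L^4}.$$
The norms $\|u_j\|_{L^4}$ tend to zero with $\tau$, and $\|u\|_{L^4}\le C\|u\|_\tau$ by Proposition \ref{half} iii). For small $\tau$, \eqref{diff} gives $\|u\|_\tau\le\frac12\|u\|_\tau$. Hence $u=0$ and $q=0$. \hfill$\square$

\bigskip
{\em We now cross the collision time.} If $T_*=\infty$, as is the case for $N=0$, Theorem \ref{theo1} is proved. Otherwise, consider the connected components of $\cup_iS^i(T_*)$. We remove from $\Omega$ those that meet $\pa\Omega$, and obtain an open set $\Omega'$. The other components are disjoint compact connected subsets of $\Omega'$, and there are fewer than $N$ of them. They are the solids of a {\em reduced system}. As its initial velocity at time $T_*$, we take a weak $L^2$ limit $v_*$ of $v(t_n)$, for some $t_n\uparrow T_*$.

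A field with $D(\varphi)=0$ near a connected set is one rigid field near that set. If the set meets $\pa\Omega$ and $\varphi\in C_c^\infty(\Omega)$, this rigid field is zero. Consider a continuation in which the components move rigidly and those touching the wall stay at rest. After $T_*$, the original and the reduced systems then have the same test fields and the same spaces $V$.

A test field given for $t\ge T_*$ extends to slightly earlier times as a constant in $t$, and can then be cut off. Letting $t_n\to T_*$ in \eqref{var}, we see that such a continuation is a weak solution of the original system if and only if it is a weak solution of the reduced system with initial velocity $v_*$. It is sticking for one system exactly when it is for the other. Every sticking solution is a continuation of this kind. Finally,
$$\int\rho(T_*)|v_*|^2\le\liminf_n\int\rho|v|^2(t_n),$$
so that \eqref{energy} is preserved. Theorem \ref{theo1} follows by induction on $N$. \hfill$\square$

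\section{The collision results}
We now prove Theorems \ref{theo2} and \ref{theo3}. An {\em obstacle} $\Ob$ is the set $\R^3\setminus\Omega$ or, in situation (C), its union with some of the grains, placed anywhere in $\overline\Omega$. For a compact set $S$, the thin part of the gap is
$$\Gamma_\delta(S,\Ob)=\{x\in\R^3,\ \dist(x,S)\le\delta,\ \dist(x,\Ob)\le\delta\}.$$
Randomness enters through the following statement, which is proved in the appendix.

\begin{proposition}\label{thin}
In each of the situations (A), (B), (C), there are exponents
\begin{equation}\label{expo}
\tfrac12<a\le1,\qquad b\ge2a,\qquad2a+b>3,\qquad\mbox{with }\ 2a+b>4\ \mbox{ if }s<\tfrac43,
\end{equation}
for which the following holds almost surely, with some constants $k$ and $C$. Let $\Ob$ be any obstacle, let $S$ be one of the remaining solids in any position disjoint from $\Ob$, and let $0<\delta\le1$. Then $\Gamma_\delta(S,\Ob)$ has volume at most $C\delta^b$, and lies in $k$ vertical cylinders of radius $C\delta^a$.
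\end{proposition}

We fix such a realization, with the H\"older regularity recalled in the introduction. Both theorems will follow from the next proposition. Norms without a subscript are $L^2(\R^3)$ norms.

\begin{proposition}\label{test}
Let $v$ be a weak solution and $\Ob$ an obstacle. Assume that on $[t_0,t_1]$ each solid is either a fixed part of $\Ob$, or disjoint from $\Ob$. Let $S(t)\neq\emptyset$ be the union of the solids of the second kind, and $h(t)=\min(1,\dist(S(t),\Ob))$. If $s\ge4/3$, assume (A) or (B).

Then there is a test field $w$ on $[t_0,t_1]$, Lipschitz in time, equal to $e_3$ near $S(t)$ and to $0$ near $\Ob$, such that
\begin{gather}
\|w\|\le C,\qquad\|\na w\|^2\le Ch^{-\beta},\label{w1}\\
\Bigl|\int\rho v\cdot(\pa_tw+v\cdot\na w)\Bigr|\le C\|\na v\|^{2-\nu}\|v\|^\nu\qquad\mbox{for }\nu=0\mbox{ and }\nu=\nu_0 .\label{w2}
\end{gather}
Here $0\le\beta<1$, $\beta=0$ if $s<4/3$, and $0<\nu_0<1$. The constants do not depend on the solution, the obstacle, the time interval or the densities of the solids.
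\end{proposition}
For $s<4/3$, \eqref{w1} says that the Stokes resistance to a vertical translation is bounded over all positions. We first show how the theorems follow.

\medskip
{\bf Proof of Theorem \ref{theo2}.} By \eqref{energy}, the kinetic energy and the total dissipation are at most $E_0$. Consider an interval $[t_0,t_1]$ as in Proposition \ref{test}. We have $\int\rho f\cdot w=-W$, where $W\ge\min_iW^i$ is the apparent weight of $S(t)$. We use $w$ in \eqref{var}, between times close to $t_0$ and $t_1$. With $\beta=\nu=0$, we get
$$W(t_1-t_0)\le C\Bigl(\sqrt{E_0}+E_0+\sqrt{E_0(t_1-t_0)}\Bigr).$$
Hence $t_1-t_0\le C(1+E_0)$. The choice $\Ob=\R^3\setminus\Omega$, $t_0=0$ gives the first claim.

For a sticking solution in situation (C), call deposit the set of grains linked to $\pa\Omega$ by a chain of contacts. The deposit is at rest and can only grow. On a compact interval where it is constant and incomplete, we apply the previous bound, with $\Ob$ the union of $\R^3\setminus\Omega$ and of the deposit. So each of the at most $N$ incomplete stages lasts at most $C(1+E_0)$. \hfill$\square$

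\medskip
{\bf Proof of Theorem \ref{theo3}.} Constants do not depend on $m$ or on $\kappa\le1$. Let $T_*\le\infty$ be the first collision time, and
$$\bar t=1+2L\bigl(L-\inf_\Omega x_3\bigr),\qquad I(t)=\int_0^th^{-\beta},\qquad I_0=\int_0^{\bar t}(c_0t)^{-\beta}dt .$$
The constant $c_0>0$, specified below, depends only on $L$ and on the floor. Take $t_1<\min(T_*,\bar t)$ such that $I(t_1)\le2I_0$. On $(0,t_1)$, define $r$ and $\Lambda$ by
$$m\dot z=-mU-Wt+r(t),\qquad\Lambda(t)=\frac12\int\rho|v|^2-\frac12m\dot z^2+\mu\int_0^t\|\na v\|^2 .$$
Thus $\Lambda$ is the sum of the kinetic energy of the fluid, of $\frac12\int_{S(t)}\rho|v-\dot ze_3|^2$, and of the dissipation. Let $r^*(t)$ and $\Lambda^*(t)$ be the essential suprema of $|r|$ and $\Lambda$ on $(0,t)$.

As $W\le mg$, \eqref{energy} gives $|\dot z|\le C$. Hence $\|v\|^2\le C(1+\Lambda)$. Inserting the definition of $r$ in \eqref{energy}, we also find
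\begin{equation}\label{Lam}
\Lambda(t)\le\Lambda_0+\Bigl(U+\frac{Wt}m\Bigr)r(t)-\frac{r(t)^2}{2m}-\frac Wm\int_0^tr\ \le\ \Lambda_0+Cr^*(t).
\end{equation}
Next, we use in \eqref{var} the field $w$ of Proposition \ref{test} on $[0,t_1]$. The solid contributes $m\dot z$ to $\int\rho v\cdot w$. So, for any $\eta>0$,
\begin{align*}
r^*(t)&\le C\Bigl(\sqrt{\Lambda_0}+\sqrt{(1+I_0)\Lambda^*(t)}+\int_0^t\|\na v\|^{2-\nu_0}\|v\|^{\nu_0}\Bigr)\\
&\le\eta\Lambda^*(t)+C_\eta\Bigl(1+\Lambda_0+\int_0^t\Lambda^*\Bigr).
\end{align*}
We combine this with \eqref{Lam}, choose $\eta$ small, and apply Gronwall's lemma. We get $\Lambda^*+r^*\le C(1+\Lambda_0)\le C\kappa m$. Therefore, a.e. on $(0,t_1)$,
\begin{equation}\label{cone}
\dot z\le-U+C\kappa,\qquad|v-\dot ze_3|\le C\sqrt\kappa\ \mbox{ on }S(t).
\end{equation}
For small $\kappa$, this gives $\dot z\le-U/2$.

We claim that $I(t_1)\le I_0$. This is clear if $\beta=0$. If $\beta>0$, the floor is a Lipschitz graph. By \eqref{cone}, for small $\kappa$, the height above the floor of each point of the solid decreases at rate at least $U/4$. As these heights are still positive at $t_1$, we get $h(t)\ge c_0(t_1-t)$. This fixes $c_0$ and proves the claim.

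By continuity of $I$, the bound $I(t_1)\le2I_0$ then holds for all $t_1<\min(T_*,\bar t)$. So $\dot z\le-U/2$ up to $\min(T_*,\bar t)$. The choice of $\bar t$ forces $T_*<\bar t$. \hfill$\square$

\subsection{Construction of the test function}
We look for $w=\curl(\chi A)$. The cut-off $\chi$ separates the solids from the obstacle. The potential $A$ satisfies $\curl A=e_3$, and must be small where $\chi$ varies quickly.

Let $\delta_n=2^{-n}$, $n\ge0$. Let $\sigma(t)$ be the integral from $t_0$ to $t$ of the largest speed of a point of $S$. The Hausdorff distance between $S(t)$ and $S(t')$ is at most $|\sigma(t)-\sigma(t')|$. As $v$ is rigid on sets of positive measure,
\begin{equation}\label{sigma}
\dot\sigma\le C\|v\|_{L^6}\le C\|\na v\| .
\end{equation}

{\em Step 1: The cut-off.} Let $Z$ be a Lipschitz function, equal to $1$ on $[0,5/8]$ and to $0$ on $[7/8,\infty)$. For a closed set $K$, let $\zeta_n[K]$ be the mollification at scale $\delta_n/8$ of $Z(\dist(\cdot,K)/\delta_n)$. It equals $1$ within distance $\delta_n/2$ of $K$, and $0$ beyond distance $\delta_n$. With the convention $\zeta_{-1}=1$, we set
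$$\chi_n=\bigl(\zeta_{n-1}[\Ob]-\zeta_n[\Ob]\bigr)\,\zeta_n[S(t)],\qquad\chi=\sum_{n\ge0}\chi_n .$$
The function $\chi_n$ is supported in $U_n(t)$, where
$$U_0=\{\dist(\cdot,S)\le1\},\qquad U_n=\{\dist(\cdot,S)\le\delta_n,\ \dist(\cdot,\Ob)\le2\delta_n\},\quad n\ge1 .$$
In particular, $\chi_n=0$ if $3\delta_n<h$. So the sum is finite, $\chi$ has compact support in $\R^3\setminus\Ob$, and $\chi=1$ within distance $h/8$ of $S(t)$. By the construction and Proposition \ref{thin},
\begin{equation}\label{chi}
|\na^j\chi_n|\le C_j\delta_n^{-j},\qquad|\pa_t\na^j\chi_n|\le C_j\dot\sigma\,\delta_n^{-j-1},\qquad|U_n|\le C\delta_n^b .
\end{equation}

{\em Step 2: Following the thin spots.} Write $x=(x',x_3)$. Let $K_0(t)\subset\R^2$ be the horizontal projection of the $2$-neighborhood of $S(t)$. For $n\ge1$, let $K_n(t)$ be that of $\Gamma_{2\delta_n}(S(t),\Ob)$. These sets decrease with $n$. The disks that cover them need not move continuously, so we use the partition of unity in time
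$$\pi_{n,j}(t)=\bigl(1-|\sigma(t)/\delta_n-j|\bigr)_+,\qquad j\in{\mathbb Z}.$$
For each $\pi_{n,j}\not\equiv0$, choose a time $t_{n,j}$ at which it is positive. Whenever $\pi_{n,j}(t)>0$ and $n\ge2$, $K_n(t)$ lies in the projection of $\Gamma_{4\delta_n}(S(t_{n,j}),\Ob)$. For $n\le1$, it lies in the projection of the $4$-neighborhood of $S(t_{n,j})$. We cover this projection by at most $Nk$ open disks of a common radius $r=C\delta_n^a$, using no disk if it is empty.

If two centers are within $5r$ of each other, we delete one and multiply $r$ by $6$. After at most $Nk$ such operations, we have a covering $\mathcal D_{n,j}$ by disks of radius comparable to $\delta_n^a$, whose doubles are disjoint.

For $D\in\mathcal D_{n,j}$, let $\psi_D$ be a standard cut-off, equal to $1$ on $D$ and supported in its double. For $\alpha=(j,D)$, let $c_\alpha$ be the center of $D$, and
$$e_{n,\alpha}(t,x')=\pi_{n,j}(t)\psi_D(x'),\qquad\bar c_n=\sum_\alpha e_{n,\alpha}c_\alpha .$$
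For each $n$ and $t$, only a bounded number of the $e_{n,\alpha}$ are nonzero. Near $K_n(t)$, they are locally constant in $x'$ and their sum is $1$.

\medskip
{\em Step 3: The potential.} With $y^\bot=(-y_2,y_1)$, we set
\begin{gather*}
\gamma_n=\frac12\sum_{\alpha,\alpha'}e_{n,\alpha}\,e_{n+1,\alpha'}\,(c_\alpha-c_{\alpha'})^\bot\cdot(x'-c_{\alpha'}),\\
A(t,x')=\frac12(x'-\bar c_0)^\bot+\sum_{n\ge0}\na\gamma_n .
\end{gather*}
The last sum is finite, because $\min h>0$. We view $A$ as a horizontal field on $\R^3$. Near $K_0(t)\times\R$, $\curl A=e_3$. Near $K_{n+1}(t)$, $\na\gamma_n=\frac12(\bar c_n-\bar c_{n+1})^\bot$. The sum telescopes:
\begin{equation}\label{tele}
A=\frac12\sum_\alpha e_{n,\alpha}(x'-c_\alpha)^\bot+\sum_{l\ge n}\na\gamma_l\qquad\mbox{near }K_n(t).
\end{equation}
Finally, we define
$$w=\curl(\chi A)=\sum_nw_n,\qquad w_n=\chi_ne_3+\na\chi_n\times A .$$
This field is divergence-free, smooth in $x$ and Lipschitz in $t$. It equals $e_3$ near $S(t)$, and has compact support in $\R^3\setminus\Ob$.

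\subsection{Proof of Proposition \ref{test}}
A term of $\gamma_l$ is nonzero only where two doubled disks overlap. There, $|c_\alpha-c_{\alpha'}|+|x'-c_{\alpha'}|\le C\delta_l^a$. Hence, for a.e. $t$,
$$|\na\gamma_l|\le C\delta_l^a,\qquad|\na^2\gamma_l|\le C,\qquad|\pa_t\na\gamma_l|\le C\dot\sigma\,\delta_l^{a-1},$$
and these functions vanish outside a planar set of area $C\delta_l^{2a}$. As the solids are bounded, the part of $U_n$ above this set has volume at most $C\min(\delta_n^b,\delta_l^{2a})$. The first term in \eqref{tele} obeys the same pointwise bounds as $\na\gamma_n$.

The projection of $U_n(t)$ lies in $K_n(t')$ for all $t'$ close to $t$. So we may differentiate \eqref{tele} on $U_n$, in space and in time. Since $a>1/2$ and $b\ge2a$, we obtain
\begin{align*}
\|A\|_{L^\infty(U_n)}&\le C\delta_n^a,\\
\|\na A\|_{L^2(U_n)}&\le C\delta_n^{b/2}+C\sum_{l\ge n}\min(\delta_n^{b/2},\delta_l^a)\le C(1+n)\delta_n^{b/2},\\
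\|\pa_tA\|_{L^2(U_n)}&\le C\dot\sigma\sum_{l\ge n}\delta_l^{2a-1}\le C\dot\sigma\,\delta_n^{2a-1}.
\end{align*}
Together with \eqref{chi}, this gives
\begin{equation}\label{wn}
\|w_n\|_{L^\infty}\le C\delta_n^{a-1},\qquad\|\na w_n\|\le C(1+n)\,\delta_n^{\frac{2a+b-4}2},\qquad\|\pa_tw_n\|\le C\dot\sigma\,\delta_n^{2a-2}.
\end{equation}
In particular $\|w_n\|\le C\delta_n^{2a-1}$, which is summable. We sum the second bound over $\delta_n\ge h/3$. This yields \eqref{w1}, with $\beta=0$ if $2a+b>4$, and with any $\beta\in(4-2a-b,1)$ otherwise.

\medskip
We turn to \eqref{w2}. The density equals $\overline\rho$ wherever $\pa_tw$ or $\na w$ is nonzero. We integrate the convective term by parts, and use \eqref{sigma} and \eqref{wn}:
\begin{equation}\label{quad}
\Bigl|\int\rho v\cdot(\pa_tw+v\cdot\na w)\Bigr|=\overline\rho\,\Bigl|\int v\cdot\pa_tw-(v\cdot\na v)\cdot w\Bigr|\le C\|\na v\|\sum_n\delta_n^{2a-2}\|v\|_{L^2(U_n)} .
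\end{equation}
We claim that
$$\|v\|_{L^2(U_n)}\le C\delta_n^p\|\na v\|\qquad\mbox{for some }p>2-2a .$$
If $s<4/3$, we use $\|v\|_{L^2(U_n)}\le|U_n|^{1/3}\|v\|_{L^6}$, and $p=b/3>(4-2a)/3>2-2a$. If $s\ge4/3$, $\Ob$ is the region below a Lipschitz graph. Poincar\'e's inequality on vertical segments then gives $p=1$ for $n\ge1$, and Sobolev's inequality handles $n=0$.

It follows that $\|v\|_{L^2(U_n)}\le C\delta_n^{p(1-\nu)}\|\na v\|^{1-\nu}\|v\|^\nu$. Choose $\nu_0>0$ such that $p(1-\nu_0)>2-2a$. The sum in \eqref{quad} then converges for $\nu=0$ and $\nu=\nu_0$, which proves \eqref{w2}. \hfill$\square$

\appendix
\section*{Appendix: Proof of Proposition \ref{thin}}
The thin part of the gap is a set of near-minimizers of a random function. We show that it is covered by a bounded number of small disks, with a probability high enough for a union bound over all positions. The idea that a random or generic perturbation leaves few minimizers is familiar from the isolation lemma \cite{MVV} and, for finite-dimensional families, from \cite{BC}. Mills' ratio is a usual tool for Gaussian anti-concentration, see \cite{CCK}.

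\begin{lemma}\label{order}
Let $Y_i=a_i+\eta_i$, $1\le i\le n$, with $a_i\in\R$ and $\eta_i$ independent standard Gaussian variables. Let $1\le l<n$, $L\ge1$ and $t>0$. The probability that the $l+1$ smallest $Y_i$ lie in an interval of length $t$ is at most $(CLt)^l+ne^{-L^2/2}$, with $C$ universal.
\end{lemma}

{\bf Proof of the lemma.} We condition on the set $J$ of indices of the $l+1$ smallest values, and on $(Y_i)_{i\notin J}$. The variables $\eta_j$, $j\in J$, are then independent Gaussians, conditioned on
$$\eta_j<t_j:=\min_{i\notin J}Y_i-a_j .$$
If all $t_j\ge-L$, their densities are at most $CL$, by Mills' inequality. The conditional probability that $l$ of the $Y_j$ lie within $t$ of the remaining one is then at most $(2CLt)^l$. If some $t_j<-L$, then $\min_i\eta_i<-L$, an event of probability at most $ne^{-L^2/2}$. \hfill$\square$

\begin{lemma}\label{near}
Let $X$ be a rough field of index $s$, and let $s'>s$, $p>0$. There are $k$ and $C$ such that the following holds for every nonempty deterministic compact set $K\subset\Sigma\times\R$ and every $0<r<1$. With probability at least $1-Cr^p$, the projection on $\Sigma$ of
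$$\mathcal N=\Bigl\{(y,z)\in K,\ z-X(y)\le\min_K(z-X)+r^{s'}\Bigr\}$$
is covered by $k$ disks of radius $r$.
\end{lemma}

{\bf Proof of the lemma.} We may assume that $r$ is small. Cover $\Sigma$ by the closed disks of radius $r$ centered on a maximal $r$-separated set. These disks split into a bounded number of classes, in each of which the centers are $5r$ apart. Let $D_1,\dots,D_n$, $n\le Cr^{-2}$, be one class. It is enough to show that, for a large fixed $l$, the projection of $\mathcal N$ meets more than $l$ of these disks with probability $O(r^p)$.

Take standard cut-offs $\psi_i$, equal to $1$ on $D_i$ and supported in its double. Their supports are disjoint, so $\|\sum t_i\psi_i\|_{H^j}\le Cr^{1-j}|t|$ for $t\in\R^n$ and $j=0,3$. By interpolation,
$$\Bigl\|r^s\sum_it_i\psi_i\Bigr\|_{H^{s+1}}\le C|t| .$$
Define $B:\R^n\to\ell^2$ by
$$c\,r^s\sum_it_i\psi_i=\eps\sum_j(1+\lambda_j)^{-\frac{s+1}2}(Bt)_j\,\phi_j .$$
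For a small $c>0$, independent of $r$, we have $\|B\|\le1$. Let $\eta'$ be a standard Gaussian vector of $\R^n$, independent of $\xi=(\xi_j)$, and set
$$\eta=B^*\xi+(I-B^*B)^{1/2}\eta' .$$
Then $\eta$ is a standard Gaussian vector. It is uncorrelated with $\xi-B\eta$, hence independent of it. By \eqref{field}, this means that
$$X=X'+c\,r^s\sum_i\eta_i\psi_i,\qquad\mbox{with }X'\mbox{ independent of }\eta .$$

Discard the disks for which $K\cap(D_i\times\R)$ is empty. For the others, the minimum of $z-X$ on this set is $m_i=m_i'-cr^s\eta_i$, where $m_i'$ depends only on $X'$. If the projection of $\mathcal N$ meets $l+1$ disks, the $l+1$ smallest $m_i$ lie in an interval of length $r^{s'}$. We condition on $X'$, and apply Lemma \ref{order} with $t=r^{s'-s}/c$ and $L=r^{-(s'-s)/2}$. The probability is at most
$$\bigl(Cr^{(s'-s)/2}\bigr)^l+Cr^{-2}\exp\bigl(-r^{-(s'-s)}/2\bigr),$$
which is $O(r^p)$ for $l$ large. \hfill$\square$

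\medskip
{\bf Proof of Proposition \ref{thin}.} Take $\theta=1$ if $s>1$, and $\theta$ slightly below $s$ if $s\le1$. The rough fields are almost surely in $C^{0,\theta}$. Take $\gamma$ slightly below $\theta/s$, and $s'$ with $s<s'<\theta/\gamma$. Note that $\gamma<1$.

\medskip
{\em Step 1: Coordinates.} Let $\mathcal Z$ be the rough member of the pair $(S,\Ob)$: the floor in (A), the grain $S$ in (B) and (C). Let $\mathcal Y$ be the other member. We work in the frame of $\mathcal Z$. We use the coordinates $(y,z)=(x',x_3)$ in (A), and $(y,z)=(x/|x|,\ln|x|)$ in (B) and (C). Thus $\mathcal Z=\{z\le X(y)\}$.

In (C), we condition on the shapes of the other grains. In all cases, $\mathcal Y$ then ranges over a deterministic family, parametrized by at most $N$ isometries. It is enough to argue on the event $\sup|X|\le M$, for each integer $M$. Set $\mathcal A=\{|z|\le M+1\}$.

\medskip
{\em Step 2: A union bound over positions.} The relevant isometries stay in a compact set. In (A) this holds up to integer horizontal translations, and in (B) up to the symmetries of the plane. We take a net of mesh comparable to $\delta$ in this set. For each small dyadic $\delta$, this yields a deterministic list of at most $C\delta^{-6N}$ compact subsets of $\mathcal A$. For every $\mathcal Y$, one of them, $K$, satisfies
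$$\mathcal A\cap\{\dist(\cdot,\mathcal Y)\le\delta\}\ \subset\ K\ \subset\ \{\dist(\cdot,\mathcal Y)\le3\delta\}.$$
We apply Lemma \ref{near} to the images of these sets in $\Sigma\times\R$, with $r=\delta^\gamma$ and $\gamma p>6N$. By the Borel-Cantelli lemma, almost surely its conclusion holds for all of them, for all small dyadic $\delta$.

Now let $\mathcal Y$ be disjoint from $\mathcal Z$, and $\delta$ be small. By H\"older continuity, $|z-X(y)|\le C\delta^\theta$ on $\Gamma_\delta$. In particular $\Gamma_\delta\subset K$. Also, $z-X(y)\ge-C\delta^\theta$ on $K$. As $2C\delta^\theta\le r^{s'}$ for small $\delta$, $\Gamma_\delta$ is contained in the set $\mathcal N$ of Lemma \ref{near}. Hence
$$\Gamma_\delta\subset\bigcup_{i=1}^k\bigl\{y\in D_i,\ |z-X(y)|\le C\delta^\theta\bigr\},$$
where the $D_i$ are disks of radius $\delta^\gamma$. In (A), lifting from the torus to $\R^2$ multiplies $k$ by a number that depends only on the diameter of the solid.

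\medskip
{\em Step 3: The exponents.} The last inclusion gives the volume bound, with $b=2\gamma+\theta$. For the cylinders, we treat the three situations in turn.
\begin{description}
\item[(A)] The $k$ pieces lie in vertical cylinders of radius $\delta^\gamma$. We take $a=\gamma$.
\item[(B)] The set $\Gamma_\delta$ lies within $\delta$ of a plane, whose distance to the center of the grain is at least $e^{-M}$. Inside $\mathcal A$, the cone over $D_i$ cuts this slab in a set of diameter at most $C\delta^\gamma$. We take again $a=\gamma$.
\item[(C)] The function $X$ varies by at most $C\delta^{\gamma\theta}$ on $D_i$. So each piece has diameter at most $C\delta^{\gamma\theta}$, and we take $a=\gamma\theta$.
\end{description}
Non-dyadic values of $\delta$ follow by monotonicity. Values bounded away from zero are covered by enlarging $C$, since the solids are bounded.

It remains to check \eqref{expo}. We always have $a\le1$ and $b\ge2a$. If $s>1$, then $a$ is close to $1/s>1/2$, and $2a+b$ is close to $1+4/s$. This exceeds $3$ for $s<2$, and exceeds $4$ for $s<4/3$. If $s\le1$, then $(a,\,2a+b)$ is close to $(1,\,4+s)$ in (A) and (B). In (C) it is close to $(s,\,2+3s)$, which suffices because $s>2/3$. This ends the proof. \hfill$\square$

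\end{document}
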